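\documentclass[reqno, 11pt, letterpaper]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\ls}{\lesssim}
\newcommand{\gs}{\gtrsim}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\vt}{\vartheta}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\av}{\mathrm{av}}
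\newcommand{\bz}{\boldsymbol{\zeta}}
\newcommand{\bs}{\boldsymbol{\sigma}}
\newcommand{\bp}{\mathbf{p}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Equipartition in the FPU system]{Energy transfer and equipartition in the Fermi--Pasta--Ulam system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
In this paper, we construct solutions to the periodic Fermi--Pasta--Ulam (FPU) system that carry the energy from a single long wave to equipartition, at arbitrarily small energy per particle and uniformly in the number of particles. More generally, we show that the energies of finitely many normal modes can follow any prescribed continuous curve with constant sum, up to an arbitrarily small error. This holds for every analytic potential that has a nonzero cubic term and does not agree with a Toda potential to fourth order, in particular for the original $\alpha$-model. The transfer time is proportional to the inverse of the energy per particle. This time scale is optimal, and on it the Toda exception is necessary.
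\end{abstract}

\section{Introduction}

The Fermi--Pasta--Ulam (FPU) system is a chain of equal masses joined by weakly nonlinear springs. In the computations reported in \cite{FPU}, all the energy was given to one long wave, in the expectation that it would spread evenly over the normal modes. It stayed in a few of them. The question behind the experiment has remained: can the nonlinearity take a long wave of small amplitude to equipartition, and how much time does it need?

The rigorous theory has mainly explained why the energy does \emph{not} move. Zabusky and Kruskal \cite{ZK} traced the phenomenon to the Korteweg--de Vries (KdV) equation. Schneider and Wayne \cite{SW} justified the approximation by two counter-propagating KdV waves, and Bambusi and Ponno \cite{BP} used a KdV normal form to prove metastability of the low modes. Hong, Kwak, and Yang \cite{HKY} brought dispersive estimates to the problem and asked for finite-energy data and long times. Both were recently obtained by Koch and Liu \cite{KL} (see also Hong and Jang \cite{HJ}). Other stability results rest on integrable normal forms for a fixed number of particles \cite{R,HK}, or on adiabatic invariants in the Gibbs ensemble \cite{MBC,GMMP}. We refer to \cite{BCM} for a survey.

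Much less is known in the opposite direction. Kinetic theory attributes the eventual thermalization of long chains to resonances among four waves \cite{LS,L,OVPL}; see \cite{GLM} for a review and \cite{VW} for work toward a rigorous derivation. For the nonlinear Schr\"odinger equation on the two-dimensional torus, Colliander, Keel, Staffilani, Takaoka, and Tao \cite{CKSTT} constructed solutions that move energy to high frequencies (see also \cite{GK}). Transfer of energy has also been proved in certain lattices of pendula \cite{KLS,GG}. For the FPU system itself, to the best of our knowledge, no solution of arbitrarily small energy per particle was known to pass from long waves to equipartition.

In this article, we construct such solutions. Consider the Hamiltonian
\begin{equation}\label{Ham}
H(q,p)=\sum_{x\in\Z/N\Z}\frac{p_x^2}{2}+V(q_{x+1}-q_x),
\end{equation}
where $V$ is real analytic near $0$ and
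\begin{equation}\label{V}
V(0)=V'(0)=0,\quad V''(0)>0,\quad V'''(0)\neq0,\quad V''(0)V^{(4)}(0)\neq V'''(0)^2.
\end{equation}
The first three conditions are those under which the KdV limit holds. The last says that $V$ does not agree with a Toda potential to fourth order. The cubic potential of \cite{FPU} and the Lennard-Jones potential satisfy \eqref{V}. After rescaling time and momentum, we may write
$$V'(r)=r+F(r),\qquad F(r)=\alpha r^2+\beta r^3+O(r^4),$$
and the last two conditions become
\begin{equation}\label{g}
\alpha\neq0,\qquad g:=3\beta-2\alpha^2\neq0.
\end{equation}
With $r_x=q_{x+1}-q_x$, the equations of motion are
\begin{equation}\label{FPU}
\boxed{\quad\textup{(FPU)}\qquad\pa_tr_x=p_{x+1}-p_x,\qquad\pa_tp_x=V'(r_x)-V'(r_{x-1}).\quad}
\end{equation}
We always impose $\sum_xr_x=\sum_xp_x=0$.

To state the main theorem, we interlace $r$ and $p$ into one function on $\frac12\Z$,
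$$u(t,x)=r_x(t),\qquad u(t,x-\tfrac12)=-p_x(t)\qquad(x\in\Z),$$
and expand $u=\sum_\xi\hat u(\xi)e^{i\xi y}$ over $\xi\in\frac{2\pi}{N}\Z$ modulo $4\pi$. The normal modes are the traveling waves $\cos(ky-\om(k)t+\varphi)$ with $k\in(0,2\pi)$. Their frequency and group velocity are
$$\om(k)=2\sin(k/2),\qquad v(k)=\cos(k/2).$$
Long waves correspond to $k$ near $0$ or $2\pi$. The harmonic energy per particle is
$$\|u\|_\av^2:=\frac1N\sum_{x}\frac{r_x^2+p_x^2}{2}=\sum_{0<k<2\pi}E_k,\qquad E_k:=2|\hat u(k)|^2,$$
and $E_k$ is the part carried by the mode $k$.

\begin{theorem}[Prescribed transfer of energy]\label{main}
Suppose that $V$ satisfies \eqref{V}. Let $k_1,\dots,k_n\in(0,2\pi)$ be distinct, let $e_1,\dots,e_n:[0,1]\to[0,1]$ be continuous with $\sum_ie_i\equiv1$, and let $\delta>0$. Then there exist $k_1',\dots,k_n'$, with $|k_i'-k_i|<\delta$ and with $k_1',\dots,k_n',2\pi$ rationally independent, and positive constants $T_*,E_*,C_*,\ep_*$ such that the following holds. If
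\begin{equation}\label{regime}
0<\ep\leq\ep_*\quad\textup{and}\quad N\ep^2\geq E_*,
\end{equation}
then \eqref{FPU} has an $N$-periodic solution such that, for $0\leq t\leq T_*\ep^{-2}$, we have $\sup_y|u(t,y)|\leq C_*\ep$ and
\begin{equation}\label{mainest}
\Big\|u(t,y)-\ep\sum_{i=1}^n\sqrt{2e_i(\ep^2t/T_*)}\,\cos\big(k_i^Ny+\varphi_i(t)\big)\Big\|_\av\leq\delta\ep.
\end{equation}
Here, $k_i^N\in\frac{2\pi}{N}\Z$ satisfies $|k_i^N-k_i'|\leq C_*\ep^2$, and $\varphi_i(t)\in\R$.
\end{theorem}

Thus, the mode $k_i^N$ carries the prescribed share $e_i$ of the energy at every time. The condition \eqref{regime} only says that the energy per particle is small and the total energy is large. It covers both the thermodynamic limit, where $N\to\infty$ with $\ep$ fixed, and the limit $N\to\infty$ at bounded total energy, where the transfer takes time $O(N)$.

\begin{corollary}[From one mode to equipartition]\label{cor}
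Suppose that $V$ satisfies \eqref{V}. Let $k_0\in(0,2\pi)$ and $\delta>0$, and let $f:\R^{2m}\to\R$ be bounded and Lipschitz. Then there exist $T_*,E_*,\ep_*>0$ such that, under \eqref{regime}, there is an $N$-periodic solution with the following properties, where $t_*=T_*\ep^{-2}$.\\
$(i)$ (One mode at time $0$) For some $\varphi\in\R$ and some mode $k$ with $|k-k_0|<\delta$,
$$\big\|u(0,y)-\sqrt2\,\ep\cos(ky+\varphi)\big\|_\av\leq\delta\ep.$$
$(ii)$ (Equipartition at time $t_*$) For every interval $I\subset(0,2\pi)$,
$$\Big|\ep^{-2}\sum_{k\in I}E_k(t_*)-\frac{|I|}{2\pi}\Big|\leq\delta.$$
$(iii)$ (Thermal statistics at time $t_*$) If $\mathcal G$ is a standard Gaussian vector in $\R^{2m}$, then
$$\Big|\frac1N\sum_xf\Big(\ep^{-1}\big(r_{x+i}(t_*),p_{x+i}(t_*)\big)_{i=1}^m\Big)-\mathbb Ef(\mathcal G)\Big|\leq\delta.$$
\end{corollary}

The Gaussian law in $(iii)$ is the Gibbs measure of the harmonic chain at temperature $\ep^2$, after division by $\ep$. The wave number $k_0$ may be as small as we like. The next proposition shows that neither the time scale nor the condition $g\neq0$ can be improved.

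\begin{proposition}[Optimality]\label{opt}
Let $\alpha,\beta$ be arbitrary and $M>0$. If $\ep$ is small and an $N$-periodic solution satisfies $|u|\leq M\ep$ on the time interval $[0,t]$, then
$$\ep^{-2}\Big|\sum_kv(k)\big(E_k(t)-E_k(0)\big)\Big|\leq C\big(\ep+|g|\ep^2t+\ep^3t\big),$$
where $C$ depends only on $V$ and $M$.
\end{proposition}

Indeed, $\ep^{-2}\sum_kv(k)E_k$ is close to $\pm1$ for a long traveling wave and close to $0$ at equipartition. A solution of amplitude $O(\ep)$ therefore needs time $t\gs\ep^{-2}$ for the passage, and time $t\gs\ep^{-3}$ if $g=0$.

Our proof is based on two observations. First, resonant quartets of waves generate every redistribution of energy, up to a small error. We deduce this by duality from the classification of collisional invariants, which is due to Lukkarinen and Spohn \cite{LS}; we include a short proof of the version we need. As in \cite{CKSTT}, we then select a finite set of wave numbers that is closed under resonance. The coupling constant of each quartet is exactly $g$, an identity known in kinetic theory \cite{L}.

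Second, the chain can steer its own resonances. Left alone, a resonant exchange of energy oscillates, and it is detuned by nonlinear frequency shifts. However, because $\alpha\neq0$, a very long wave changes the local sound speed, and so it modulates the phases of all other waves at almost no cost in energy. We detune all the quartets and let such long waves restore the resonances, as in quasi-phase matching in nonlinear optics \cite{ABDP}. The slightly different speeds of the long waves act as a clock. In this way, the coupling of each quartet becomes an independent, prescribed function of time, in the spirit of control by fast oscillations \cite{AS}. No external force is applied: the long waves are part of the error in \eqref{mainest} at time $0$.

To pass from the resonant model to the chain, we use multiphase geometric optics in the Wiener algebra, as in \cite{CDS}. The quadratic nonlinearity is handled by a weight at low frequencies and two normal form transformations, an idea that we take from Schneider's justification of the Schr\"odinger approximation \cite{S}.

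We end with the limitations of the result. Our solutions are specially prepared, and we prove nothing about typical data or about times beyond $T_*\ep^{-2}$. The wave numbers are fixed before $\ep\to0$, so there is no conflict with metastability in the KdV regime $k\sim\ep^{1/2}$. Finally, the steering needs $\alpha\neq0$, and the pure $\beta$-model is not covered.

\subsection{Organization of the paper}
In Section \ref{sec:outline}, Theorem \ref{main} is reduced to three propositions. Section \ref{sec:pre} contains trigonometric identities and basic estimates. The resonant networks are constructed in Section \ref{sec:net}, and the steering is carried out in Section \ref{sec:steer}. In Section \ref{sec:lin}, we bound the linearized FPU flows, and in Section \ref{sec:conv}, we justify the modulation system. Theorem \ref{main} and Corollary \ref{cor} are proved in Section \ref{sec:proof}, and Proposition \ref{opt} in Appendix \ref{app}.

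\subsection{Notations and basic definitions}
Let $\T=\R/4\pi\Z$ and $\T^*=\T\setminus\{0,2\pi\}$. The odd function $\om$ and the even function $v=\om'$ are defined on $\T$, and $\om\neq0$ on $\T^*$. For $\xi\in\T^*$, we denote by $|\xi|$ the representative of $\xi$ or $-\xi$ in $(0,2\pi)$, and we write $\xi>0$ if $\xi=|\xi|$. The relation $\xi\equiv\eta$ means that $\xi-\eta\in\{0,2\pi\}$. We abbreviate $\om_j=\om(j)$ and $v_j=v(j)$.

We use the Wiener algebras
\begin{align*}
\cW&=\Big\{f=\sum_{\xi\in\T}\hat f(\xi)e^{i\xi y}\textup{ on }\tfrac12\Z:\ \|f\|_{\cW}=\sum|\hat f(\xi)|<\infty\Big\},\\
\cW^m&=\Big\{f=\sum_{\zeta\in\R}\hat f(\zeta)e^{i\zeta X}\textup{ on }\R:\ \|f\|_{\cW^m}=\sum(1+|\zeta|)^m|\hat f(\zeta)|<\infty\Big\}.
\end{align*}
In both cases, $\|f\|_\av^2=\sum|\hat f|^2$ is the mean square. The slow variables are $T=\ep^2t$ and $X=\ep^2y$. Implicit constants never depend on $\ep$ or $N$.

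\section{Outline of the proof}\label{sec:outline}

\subsection{Reformulation of FPU as a scalar equation}
Let $Df(y)=f(y+\frac12)-f(y-\frac12)$, which is the Fourier multiplier with symbol $i\om(\xi)$. Let $\chi=\frac12(1+e^{2\pi iy})$ be the indicator function of $\Z$ in $\frac12\Z$. Then \eqref{FPU} is equivalent to
\begin{equation}\label{scalar}
\boxed{\quad\cL u=-D\big(\chi F(u)\big),\qquad\cL:=\pa_t+D.\quad}
\end{equation}
The free waves are $\Xi_j=e^{i(jy-\om_jt)}$. The product of three of them with $e^{2\pi iy}$ is again a free wave exactly when
$$\Omega(j_1,j_2,j_3):=\om_{j_1}+\om_{j_2}+\om_{j_3}+\om(j_1+j_2+j_3)$$
vanishes. This leads to the following definition.

\begin{definition}[Quartets and networks]
$(i)$ A \emph{quartet} is a set $Q\subset\T^*$ of four points with distinct values of $|\xi|$ such that
$$\sum_{\xi\in Q}\xi=2\pi,\qquad\sum_{\xi\in Q}\om(\xi)=0.$$
$(ii)$ A \emph{network} $(\cJ,\cQ)$ is a finite set $\cJ=-\cJ\subset\T^*$ of \emph{carriers}, together with a family $\cQ=-\cQ$ of quartets contained in $\cJ$, such that:
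\begin{itemize}
\item[(N1)] if $j,l\in\cJ$ and $j+l\equiv0$, then $l=-j$;
\item[(N2)] if $j_1,j_2,j_3\in\cJ$ and $\Omega(j_1,j_2,j_3)=0$, then $j_1,j_2,j_3$ are three distinct elements of some $Q\in\cQ$.
\end{itemize}
\end{definition}

The four group velocities in a quartet are distinct. We put
$$\kappa_Q^\pm=\sum_{j\in Q}\frac{\om_j}{1\mp v_j},$$
and we let $\cQ_+$ contain one quartet from each pair $\{Q,-Q\}$. The first proposition, proved in Section \ref{sec:net}, provides a network along which the prescribed transfer is kinematically possible.

\begin{proposition}[Construction of a network]\label{P:net}
Let $k_i,e_i,\delta$ be as in Theorem \ref{main}. There exist a network $(\cJ,\cQ)$, distinct carriers $k_i'>0$ as in Theorem \ref{main}, and smooth functions $\cE_j=\cE_{-j}>0$ and $\mu_Q=-\mu_{-Q}$ on $[0,1]$, constant near the endpoints, with the following properties.\\
$(i)$ $\cE_j'=\om_j\sum_{Q\ni j}\mu_Q'$ for all $j\in\cJ$.\\
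$(ii)$ $\sum_i|\cE_{k_i'}-e_i|+\sum_{j>0,\ j\notin\{k_1',\dots,k_n'\}}\cE_j\leq\delta^2$ on $[0,1]$.\\
$(iii)$ $\kappa_Q^+\neq0$ for all $Q\in\cQ$.\\
$(iv)$ For any real numbers $(\sigma_Q)_{Q\in\cQ_+}$, there are real numbers $\sigma_j=-\sigma_{-j}$ such that $\sum_{j\in Q}\sigma_j=\sum_{j\in Q}v_j\sigma_j=\sigma_Q$ for all $Q\in\cQ_+$.
\end{proposition}

\subsection{From FPU to the modulation system}
Given a network, we look for solutions close to $\ep\sum_jA_j(T,X)\Xi_j$, where $A_{-j}=\overline{A_j}$. These waves generate a real mean flow $\ep^2(m_++m_-e^{2\pi iy})$. We write
$$\rho=\sum_{l>0}|A_l|^2,\qquad A_Q=\prod_{l\in Q}A_l,\qquad A_{Q\setminus j}=\prod_{l\in Q,\ l\neq j}A_l.$$
The envelopes obey the \emph{modulation system}
\begin{equation}\label{mod}
\boxed{\ \begin{aligned}
(\pa_T+v_j\pa_X)A_j&=-i\om_j\Big\{\big(\alpha m_++\alpha m_-+g\rho+d_j|A_j|^2\big)A_j+g\sum_{Q\ni j}\overline{A_{Q\setminus j}}\Big\},\\
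(\pa_T\pm\pa_X)m_\pm&=\mp\alpha\,\pa_X\rho,
\end{aligned}\ }
\end{equation}
where $d_j=\frac32\beta+\alpha^2\cot^2(j/2)-g$. The next proposition is proved in Sections \ref{sec:lin} and \ref{sec:conv}.

\begin{proposition}[Convergence to the modulation system]\label{P:conv}
For every network and all $T_*,M>0$, there exist $C,\ep_*>0$ such that the following holds. Suppose that $(A_j,m_\pm)$ solves \eqref{mod}, has norm at most $M$ in $C([0,T_*];\cW^4)$, and that $m_\pm(0,\cdot)$ have mean zero. Then, for $0<\ep\leq\ep_*$, \eqref{scalar} has a real solution whose Fourier coefficients at $\xi=0$ and $\xi=2\pi$ vanish, and
$$\sup_{0\leq t\leq T_*\ep^{-2}}\Big\|u-\ep\sum_{j}A_j(\ep^2t,\ep^2y)\,\Xi_j\Big\|_{\cW}\leq C\ep^2.$$
If the functions $A_j(0,\ep^2y)e^{ijy}$ and $m_\pm(0,\ep^2y)$ are $N$-periodic, then so is $u$.
\end{proposition}

\subsection{From the modulation system to a prescribed transfer}
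The last step, taken in Section \ref{sec:steer}, is to find a solution to \eqref{mod} with the energies $\cE_j$. For this, we add a set $\cS$ of \emph{spectators}. These are long waves that belong to no quartet.

\begin{proposition}[Steering]\label{P:steer}
Let $(\cJ,\cQ)$ and $\cE_j$ be given by Proposition \ref{P:net}, and let $\delta>0$. There exist a finite set $\cS$ disjoint from $\cJ$, such that $(\cJ\cup\cS,\cQ)$ is a network, and constants $T_*,M,E_*>0$ with the following property. Whenever $N\ep^2\geq E_*$, the system \eqref{mod} for this larger network has a solution that satisfies all the hypotheses of Proposition \ref{P:conv}, including periodicity, and for $0\leq T\leq T_*$,
$$\sum_{j\in\cJ}\sup_X\Big|A_j-\sqrt{\tfrac12\cE_j(T/T_*)}\,e^{i(\zeta_jX+\psi_j(T))}\Big|\leq\delta,\qquad\sum_{s\in\cS}\|A_s\|_\av^2\leq\delta^2.$$
Here, $\zeta_j$ and $\psi_j$ are real and odd in $j$, $|\zeta_j|\leq M$, and $j+\ep^2\zeta_j\in\frac{2\pi}{N}\Z$.
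\end{proposition}

\section{Preliminaries}\label{sec:pre}

\subsection{Resonance identities}
The sum-to-product formulas give
\begin{equation}\label{three}
\begin{aligned}
\om_j+\om_l-\om(j+l)&=8\sin\tfrac j4\sin\tfrac l4\sin\tfrac{j+l}4,\\
\om_j+\om_l+\om(j+l)&=8\cos\tfrac j4\cos\tfrac l4\sin\tfrac{j+l}4,
\end{aligned}
\end{equation}
and
\begin{equation}\label{four}
\om_{j_1}+\om_{j_2}+\om_{j_3}-\om(j_1+j_2+j_3)=8\sin\tfrac{j_1+j_2}4\sin\tfrac{j_1+j_3}4\sin\tfrac{j_2+j_3}4.
\end{equation}
Since $|\om(\xi)|=4|\sin\frac\xi4\cos\frac\xi4|$, it follows from \eqref{three} that
\begin{equation}\label{threelow}
|\om(\xi)-\om(\eta_1)-\om(\eta_2)|\geq\tfrac18|\om(\xi)\om(\eta_1)\om(\eta_2)|\quad\textup{whenever }\xi\equiv\eta_1+\eta_2.
\end{equation}
For $j,l\in\T^*$ with $l\neq-j$, multiplying the two identities in \eqref{three} yields
\begin{equation}\label{K}
K_{jl}:=\frac{\om(j+l)^2}{(\om_j+\om_l)^2-\om(j+l)^2}=\frac{2(1+\cos\frac{j+l}2)}{\om_j\om_l}.
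\end{equation}
In particular, $K_{jj}=\cot^2(j/2)$.

\begin{lemma}\label{L:K}
Whenever the terms are defined, we have
$$K_{jl}+K_{j,-l}=-1,\qquad K_{j_1j_2}+K_{j_1j_3}+K_{j_2j_3}=-1+\frac{2\,\Omega(j_1,j_2,j_3)}{\om_{j_1}\om_{j_2}\om_{j_3}}.$$
\end{lemma}

\begin{proof}
Put $s_i=\sin(j_i/2)$ and $c_i=\cos(j_i/2)$. Then $K_{j_1j_2}=\frac{1+c_1c_2}{2s_1s_2}-\frac12$, which gives the first identity. The second sum equals
$$\frac{s_1+s_2+s_3+s_1c_2c_3+c_1s_2c_3+c_1c_2s_3}{2s_1s_2s_3}-\frac32,$$
and the numerator is $\frac12\Omega+s_1s_2s_3$ by the addition formula for $\sin\frac{j_1+j_2+j_3}2$.
\end{proof}

\subsection{A weighted Wiener norm}
We measure errors in the norm
$$\|f\|_\ep=\sum_{\xi\in\T}\frac{|\hat f(\xi)|}{\vt(\xi)},\qquad\vt(\xi)=\big(\ep^2+|\om(\xi)|\big)^{1/2}.$$
The weight is $2\pi$-periodic, and $|\om'|\leq1$ implies that
\begin{equation}\label{weight}
\vt(\xi+\ep^2\zeta)\leq(1+|\zeta|)^{1/2}\vt(\xi).
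\end{equation}
The group $e^{-tD}$ preserves $\|\cdot\|_\ep$, and
\begin{equation}\label{norms}
\|f\|_\cW\ls\|f\|_\ep\leq\ep^{-1}\|f\|_\cW,\qquad\|Df\|_\ep\ls\|f\|_\cW.
\end{equation}
By \eqref{weight}, an envelope $f\in\cW^1$ satisfies
\begin{equation}\label{packet}
\|f(\ep^2y)e^{i\xi y}\|_\ep\leq\vt(\xi)^{-1}\|f\|_{\cW^1}.
\end{equation}

\subsection{Normal form identity}
Let $\mathcal M$ be a multilinear operator of the form
$$\widehat{\mathcal M(f_1,\dots,f_n)}(\xi)=\sum_{\eta_1+\dots+\eta_n\equiv\xi}\mathfrak m(\xi;\eta_1,\dots,\eta_n)\prod_i\hat f_i(\eta_i),$$
and suppose that $\Phi=\om(\xi)-\sum_i\om(\eta_i)$ does not vanish on the support of $\mathfrak m$. We denote by $\mathcal M^\Phi$ the operator with symbol $\mathfrak m/(i\Phi)$. The product rule gives
\begin{equation}\label{NF}
\cL\mathcal M^\Phi(f_1,\dots,f_n)=\mathcal M(f_1,\dots,f_n)+\sum_i\mathcal M^\Phi(f_1,\dots,\cL f_i,\dots,f_n).
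\end{equation}
Our norms are weighted $\ell^1$ norms, and each choice of $\eta_1,\dots,\eta_n$ has only two outputs $\xi$. Hence, multilinear bounds reduce to pointwise bounds on weighted symbols. The basic example is
\begin{equation}\label{B}
\cB(f_1,f_2):=-D(\chi f_1f_2),\quad\textup{with symbol }-\tfrac i2\om(\xi).
\end{equation}

\section{Resonant networks}\label{sec:net}

\subsection{Links and collisional invariants}
Fix $\xi\in\T^*$. For small $h$, the implicit function theorem shows that the equations
$$h_++h_-=h,\qquad\om(h_+)-\om(h_-)=\om(\xi+h)-\om(\xi)$$
have a unique small solution. It is smooth in $(\xi,h)$, and
\begin{equation}\label{hpm}
h_\pm=\tfrac12\big(1\pm v(\xi)\big)h+O(h^2)
\end{equation}
locally uniformly in $\xi$. Since $|v(\xi)|<1$, the set
$$L(\xi,\xi+h):=\{\xi+h,\ -\xi,\ -h_+,\ 2\pi-h_-\}$$
is a quartet for small $h\neq0$. We call it a \emph{link}. It moves energy between two nearby wave numbers with the help of two long waves.

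For a quartet $Q$, define
$$R_Q=\sum_{\xi\in Q}\om(\xi)\mathbf 1_{|\xi|}\in\ell^1\big((0,2\pi)\big),$$
where $\mathbf 1_k$ is the indicator function of the point $k$, and $\ell^1$ refers to counting measure.

\begin{lemma}\label{L:span}
The closed linear span of the vectors $R_Q$ is the subspace of functions with sum zero.
\end{lemma}

\begin{proof}
Each $R_Q$ has sum zero. By the Hahn--Banach theorem, it suffices to show that a function $\phi:(0,2\pi)\to[-1,1]$ annihilating every $R_Q$ is constant. Put $\psi=\om\phi$. For $\xi\in(0,2\pi)$ and small $h>0$, the link $L(\xi,\xi+h)$ gives
\begin{equation}\label{inv}
\psi(\xi+h)-\psi(\xi)=\psi(h_+)-\psi(2\pi-h_-).
\end{equation}
The right-hand side is at most $h_++h_-=h$ in absolute value. Thus, $\psi$ is Lipschitz on $[0,2\pi]$, with $\psi(0)=\psi(2\pi)=0$. Choose $\tau_n\downarrow0$ such that
$$\tau_n^{-1}\psi(\tau_nz)\to\psi_+(z),\qquad\tau_n^{-1}\psi(2\pi-\tau_nz)\to\psi_-(z)$$
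locally uniformly in $z\geq0$. The limits are Lipschitz and vanish at $0$. Taking $h=\tau_nz$ in \eqref{inv} and using \eqref{hpm}, we obtain
$$z\psi'(\xi)=\psi_+\big(\tfrac12(1+v(\xi))z\big)-\psi_-\big(\tfrac12(1-v(\xi))z\big)$$
for all $z>0$ and every point $\xi$ at which $\psi$ is differentiable. Let $\xi\to0$ along a sequence on which $\psi'$ converges. This gives $\psi_+(z)=c_+z$. Similarly, $\xi\to2\pi$ gives $\psi_-(z)=c_-z$. Therefore,
$$\psi'=\tfrac12(c_+-c_-)+\tfrac12(c_++c_-)v\quad\textup{almost everywhere}.$$
Integrating over $(0,2\pi)$ shows that $c_+=c_-$. Hence, $\psi=c_+\om$.
\end{proof}

\subsection{Local geometry of quartets}
Near a quartet $(\xi_1,\dots,\xi_4)$, the quartets form a smooth surface with tangent plane
$$\sum_id\xi_i=0,\qquad\sum_iv(\xi_i)\,d\xi_i=0.$$
Since the four velocities are distinct, any two of the $\xi_i$ are local coordinates on this surface.

\begin{lemma}\label{L:geom}
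$(i)$ The differential of $Q\mapsto\kappa_Q^+$ on the surface never vanishes.\\
$(ii)$ For a quartet $(\xi_1,\dots,\xi_4)$, we have $\Omega(\xi_1,\xi_2,-\xi_3)\neq0$.
\end{lemma}

\begin{proof}
$(i).$ We have $\om/(1-v)=2\cot(\xi/4)$, whose derivative is $-1/(1-v)$. If the differential vanished, the strictly convex function $v\mapsto1/(1-v)$ would agree with an affine function at four distinct points.

$(ii).$ We have $\Omega(\xi_1,\xi_2,\xi_3)=0$ and
$$\Omega(\xi_1,\xi_2,\xi_3)-\Omega(\xi_1,\xi_2,-\xi_3)=2\om(\xi_3)\big(1+\cos\tfrac{\xi_1+\xi_2}2\big).$$
If this vanished, then $\xi_1+\xi_2=2\pi$, so that $\xi_4=-\xi_3$. This is excluded in a quartet.
\end{proof}

\subsection{Proof of Proposition \ref{P:net}}
After a uniformly small change, we may assume that the $e_i$ are smooth and constant near the endpoints. Let $\delta'>0$ be small. By Lemma \ref{L:span}, there is a finite family $\cQ^0$ of quartets such that
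\begin{equation}\label{ideal}
\mathbf 1_{k_i}-\mathbf 1_{k_1}=\sum_{Q\in\cQ^0}c_{iQ}R_Q+f_i,\qquad\|f_i\|_{\ell^1}\leq\delta'\qquad(1\leq i\leq n).
\end{equation}
These quartets may have unwanted resonances with each other. We therefore move them independently and reconnect them by links.

\medskip
\emph{Step 1: The parameters.}
Let $\mathcal K\subset(0,2\pi)$ consist of the $k_i$ and all the points $|\xi|$ with $\xi\in Q\in\cQ^0$. For every $k\in\mathcal K$, choose a point $k'$ near $k$, which we call a \emph{hub}. For every $Q\in\cQ^0$, choose a quartet $Q'=\{\xi^Q:\xi\in Q\}$ with $\xi^Q$ near $\xi$, which we call a \emph{main quartet}. For $\xi\in Q$, let $\xi'=\pm|\xi|'$ be the signed hub near $\xi$, and put
$$L_{Q,\xi}=L(\xi^Q,\xi').$$
The free parameters are the hubs and the main quartets. They range over a small open subset $\mathcal P$ of a product of intervals and surfaces, on which we require $\xi^Q\neq\xi'$. We regard the hubs, the points $\xi^Q$, and the two long waves of each link as functions on $\mathcal P$, and call them the \emph{nodes}. Let $\cJ$ consist of their values and the negatives of these. Let $\cQ$ consist of the main quartets, the links, and their negatives.

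\medskip
\emph{Step 2: Independence of the nodes.}
We claim that, at every point of $\mathcal P$, any two nodes have linearly independent differentials. The same holds for any three nodes, unless they belong, up to sign, to one main quartet or to one link.

The cotangent space is the direct sum of the lines $\R\,dk'$ and of one plane $\Pi_Q$ for each main quartet. The four vectors $d\xi^Q\in\Pi_Q$ are pairwise independent. The four nodes of $L_{Q,\xi}$ have pairwise independent differentials in the plane spanned by $d\xi'$ and $d\xi^Q$. We say that the three nodes of this link other than the hub have \emph{type} $(Q,\xi)$. The $\Pi_Q$-component of each is a nonzero multiple of $d\xi^Q$. The two long waves also have a nonzero component along $d\xi'$.

Consider a minimal dependent set of at most three nodes. It cannot consist of hubs only, so it contains a node of some type $(Q,\xi)$. Projecting onto $\Pi_Q$ leaves two possibilities.
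\begin{itemize}
\item The set contains a second node of type $(Q,\xi)$. These two nodes span the plane of $L_{Q,\xi}$, so there is a third node with differential in that plane. Only the nodes of $L_{Q,\xi}$ have this property.
\item The set consists of three nodes of three different types $(Q,\cdot)$. The corresponding hubs are distinct, so all hub components must vanish. Thus, the three nodes belong to $Q'$.
\end{itemize}
This proves the claim.

\medskip
\emph{Step 3: Genericity.}
We show that each of the required conditions fails only on a closed nowhere dense subset of $\mathcal P$. For (N1), and for the distinctness of the absolute values of the nodes, this follows from pairwise independence.

For (N2), consider a relation $\Omega(\pm j_1,\pm j_2,\pm j_3)=0$, where $j_1,j_2,j_3$ are nodes, possibly repeated. If they are three distinct nodes of one quartet, then by Lemma \ref{L:geom} $(ii)$ the relation holds only for the signs allowed in (N2). Otherwise, the distinct nodes among them are part of a coordinate system by Step 2. The functions
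$$\Omega(j_1,j_2,j_3),\qquad\Omega(j_1,j_1,j_2),\qquad\Omega(j_1,-j_1,j_2)=2\om_{j_2},\qquad\Omega(j_1,j_1,\pm j_1)$$
are analytic and not identically zero. Hence, the relation cannot hold on an open set.

For property $(iii)$, we apply Lemma \ref{L:geom} $(i)$, noting that $(\xi^Q,\xi')$ are coordinates on the surface of quartets near $L_{Q,\xi}$. Finally, each rational relation among $k_1',\dots,k_n',2\pi$ defines a nowhere dense set. By Baire's theorem, the parameters that avoid all these sets are dense in $\mathcal P$. For such parameters, $(\cJ,\cQ)$ is a network satisfying $(iii)$.

Property $(iv)$ holds as well. Put $\sigma=0$ at the hubs. For each main quartet, solve the two equations using its own carriers, which have distinct velocities. Then solve the equations of each link using its two long waves, which belong to no other quartet.

\medskip
\emph{Step 4: The energies.}
For $Q\in\cQ^0$, the contributions of the carriers $\xi^Q$ cancel in the sum
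$$\tilde R_Q:=R_{Q'}+\sum_{\xi\in Q}R_{L_{Q,\xi}}=\sum_{\xi\in Q}\om(\xi')\mathbf 1_{|\xi'|}+(\textup{terms at the long waves}).$$
By \eqref{hpm}, the last terms tend to zero in $\ell^1$ as $\mathcal P$ shrinks. Thus, if $\mathcal P$ is small enough, moving each $k\in\mathcal K$ to its hub in \eqref{ideal} gives
$$\mathbf 1_{k_i'}-\mathbf 1_{k_1'}=\sum_{Q\in\cQ^0}c_{iQ}\tilde R_Q+f_i',\qquad\|f_i'\|_{\ell^1}\leq2\delta',$$
with $f_i'$ supported on the positive carriers. On these carriers, define
$$\cE(\tau)=\sum_ie_i(\tau)\big(\mathbf 1_{k_i'}-f_i'\big)+\sum_i|f_i'|+\frac{\delta'}{\#\cJ}>0.$$
Assign the function $\sum_ic_{iQ}e_i$ as $\mu$ to $Q'$ and to each of the four links $L_{Q,\xi}$. Then $\cE'=\sum_{Q\in\cQ^0}\mu_{Q'}'\tilde R_Q$, which is $(i)$. The left-hand side of $(ii)$ is at most $(2n+3)\delta'$, and the proof is complete. \qed

\medskip
We shall also need to add carriers without creating resonances.

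\begin{lemma}[Adding a spectator]\label{L:spec}
If $(\cJ,\cQ)$ is a network, then so is $(\cJ\cup\{s,-s\},\cQ)$ for all but finitely many $s\in\T^*$.
\end{lemma}

\begin{proof}
Condition (N1) excludes finitely many $s$. For $j,l\in\cJ$, the function $s\mapsto\Omega(s,j,l)$ can vanish identically only if $j+l=2\pi$, which is ruled out by (N1). The functions $\Omega(s,\pm s,j)$ equal $2\om_j\neq0$ at $s=0$, and $\Omega(s,s,\pm s)$ are not identically zero. All these functions are analytic on $\T$, so they have finitely many zeros.
\end{proof}

\section{Steering the modulation system}\label{sec:steer}

This section is devoted to the proof of Proposition \ref{P:steer}.

\subsection{Semilinear form}
Every solution to \eqref{mod} satisfies
\begin{equation}\label{intensity}
(\pa_T+v_j\pa_X)|A_j|^2=-2g\om_j\sum_{Q\ni j}\im A_Q.
\end{equation}
We introduce
$$n_\pm=m_\pm+\alpha\sum_{l>0}\frac{|A_l|^2}{1\mp v_l},\qquad c_l=g-\frac{2\alpha^2}{1-v_l^2}.$$
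By \eqref{intensity}, the system \eqref{mod} is equivalent to the case $W_Q=1$, $B_j=A_j$ of
\begin{equation}\label{semi}
\left\{\begin{aligned}
(\pa_T+v_j\pa_X)B_j&=-i\om_j\Big\{\Big(\alpha n_++\alpha n_-+\sum_{l>0}c_l|B_l|^2+d_j|B_j|^2\Big)B_j\\
&\hspace{6em}+g\sum_{Q\ni j}\overline{W_QB_{Q\setminus j}}\Big\},\\
(\pa_T\pm\pa_X)n_\pm&=-\alpha g\sum_{Q\in\cQ}\kappa_Q^\pm\im(W_QB_Q).
\end{aligned}\right.
\end{equation}
We consider \eqref{semi} on the network $(\cJ,\cQ)$, with general coefficients $W_Q(T,X)=\overline{W_{-Q}(T,X)}$. The plan is to find coefficients that produce the energies $\cE_j$, and then to show that spectators generate them.

\subsection{The desired couplings}
Let $T_*\geq1$ and $\tau=T/T_*$. We construct functions $\gamma_Q(T)$ for which \eqref{semi}, with $W_Q=\gamma_Q$, has an $X$-independent solution $(b_j,n^0_\pm)$ with $|b_j|^2=\frac12\cE_j(\tau)$. Set
$$n_\pm^0=\frac\alpha4\sum_{Q\in\cQ}\kappa_Q^\pm\big(\mu_Q(\tau)-\mu_Q(0)\big),\qquad P^0=\alpha n_+^0+\alpha n_-^0+\frac12\sum_{l>0}c_l\cE_l(\tau),$$
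and
$$b_j=\sqrt{\tfrac12\cE_j(\tau)}\,\exp\Big(-i\om_j\int_0^T\big(P^0+\tfrac12d_j\cE_j\big)\,dT'\Big),\qquad\gamma_Q=-\frac{i\mu_Q'(\tau)}{4gT_*b_Q}.$$
Then
$$-i\om_jg\sum_{Q\ni j}\overline{\gamma_Qb_{Q\setminus j}}=\frac{\om_j\sum_{Q\ni j}\mu_Q'}{4T_*|b_j|^2}\,b_j=\frac{\cE_j'}{2T_*\cE_j}\,b_j$$
by Proposition \ref{P:net} $(i)$. Hence, $(b_j,n_\pm^0)$ is indeed a solution.

Since $\sum_{j\in Q}\om_j=0$, the potential $P^0$ drops out of $b_Q$. Therefore,
$$\gamma_Q=T_*^{-1}a_Q(\tau)e^{iT_*\Theta_Q(\tau)},$$
where $a_Q$ and the real function $\Theta_Q$ are smooth and independent of $T_*$, and $a_Q$ is supported in $(0,1)$. Thus, $\gamma_Q$ extends to a smooth $T_*$-periodic function whose derivatives of order at most two are $O(T_*^{-1})$. Let $\cA$ be the Banach algebra of $T_*$-periodic functions with the norm
$$\|f\|_\cA=\sum_{\nu\in\frac{2\pi}{T_*}\Z}(1+|\nu|)|\hat f(\nu)|,\qquad f=\sum_\nu\hat f(\nu)e^{i\nu T}.$$
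Since $\sum_\nu(1+|\nu|)^{-2}\ls T_*$, the Cauchy--Schwarz inequality and Parseval's identity yield
\begin{equation}\label{gamma}
\|\gamma_Q\|_\cA\ls T_*^{-1/2}.
\end{equation}

\subsection{The couplings as averages of phases}
Let $\theta=(\theta_0,(\theta_Q)_{Q\in\cQ_+})$ be angle variables, and let $\langle\cdot\rangle$ denote the mean over $\theta$. Fix $\varrho>0$ so small that $\varrho|\kappa_Q^+|<1$ for all $Q$ and
\begin{equation}\label{rho}
\varrho\,\Lambda_0\leq\frac\delta8,\qquad\Lambda_0:=\sum_{j\in\cJ}\frac{|\om_j|}{1-v_j}\max\sqrt{\cE_j}.
\end{equation}
For $Z=(Z_Q)\in\cA^{\cQ_+}$, put $\|Z\|=\sum_Q\|Z_Q\|_\cA$. Write $Z_Q=Z_Q^++Z_Q^-$, where the two parts contain the frequencies $\nu\geq0$ and $\nu<0$, respectively. Define
\begin{equation}\label{Psi}
\begin{aligned}
\Psi^Z(T,\theta)&=\varrho\cos\theta_0+2\re\sum_{Q\in\cQ_+}\Big\{Z_Q^+(T)e^{i\theta_Q}+\overline{Z_Q^-(T)}e^{i(\theta_0-\theta_Q)}\Big\},\\
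W_Q^Z(T,\theta)&=\exp\big(i\theta_Q-i\kappa_Q^+\Psi^Z(T,\theta)\big)\qquad(Q\in\cQ_+),
\end{aligned}
\end{equation}
and $W_{-Q}^Z=\overline{W_Q^Z}$. The functions $Z_Q^+$ and $\overline{Z_Q^-}$ contain only nonnegative frequencies. This is needed below, because spectators always travel more slowly than sound.

\begin{lemma}\label{L:IFT}
If $T_*$ is large, then there exists $Z$ with $\|Z\|\ls T_*^{-1/2}$ such that $\langle W_Q^Z\rangle=\gamma_Q$ for all $Q$.
\end{lemma}

\begin{proof}
The map $Z\mapsto(\langle W_Q^Z\rangle)_{Q\in\cQ_+}$ is smooth on the real Banach space $\cA^{\cQ_+}$ and vanishes at $0$. As $\cA$ is a Banach algebra, its second derivative on the unit ball is bounded independently of $T_*$. Its derivative at $0$ is
$$Z\mapsto\Big(-i\kappa_Q^+\Big\{J_0(\kappa_Q^+\varrho)\,\overline{Z_Q^+}-iJ_1(\kappa_Q^+\varrho)\,\overline{Z_Q^-}\Big\}\Big)_{Q\in\cQ_+},$$
where $J_0$ and $J_1$ are Bessel functions. Both factors are nonzero, because $0<|\kappa_Q^+\varrho|<1$. Thus, the derivative has an inverse whose norm is independent of $T_*$. The lemma follows from \eqref{gamma} and the inverse function theorem.
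\end{proof}

We now fix $T_*$ and $Z$ such that
\begin{equation}\label{Zsmall}
2\|Z\|\leq\varrho,\qquad4\alpha^{-2}\|Z\|\leq\delta^2/2.
\end{equation}
Constants may depend on these choices from here on. We also fix a vector $\bs=(\sigma_0,(\sigma_Q)_{Q\in\cQ_+})$ with rationally independent entries such that $\sigma_0>\sigma_Q>0$.

\begin{lemma}[Averaging]\label{L:avg}
For every $\delta_1>0$, there exist $\delta_2,\lambda_0>0$ with the following property. Suppose that $\lambda\geq\lambda_0$, $|\bz-\lambda\bs|\leq1$, and $W_Q\in C([0,T_*];\cW^0)$ satisfy
\begin{equation}\label{Wclose}
\sup_{0\leq T\leq T_*}\big\|W_Q(T,X)-W_Q^Z\big(T,(X-T)\bz\big)\big\|_{\cW^0}\leq\delta_2.
\end{equation}
Then the solution to \eqref{semi} with initial data $B_j=b_j(0)$, $n_\pm=0$ exists on $[0,T_*]$. It is bounded in $\cW^0$ by a constant, and $\|B_j-b_j\|_{\cW^0}\leq\delta_1$.
\end{lemma}

\begin{proof}
The oscillations of $W_Q^Z$ travel with velocity $1$. They are therefore resonant with $n_+$, but with no other unknown. We put
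$$n^{\rm osc}(T,\theta)=-\alpha g\sum_{Q\in\cQ}\kappa_Q^+\int_0^T\im\big\{(W_Q^Z(T',\theta)-\gamma_Q(T'))b_Q(T')\big\}\,dT',$$
which has mean zero in $\theta$. Consider $Y^0=(b_j,\,n_+^0+n^{\rm osc},\,n_-^0)$, evaluated at $\theta=(X-T)\bz$, as an approximate solution to \eqref{semi} with coefficients $W_Q^Z$. It solves the equation for $n_+$ exactly. In each of the other equations, the defect has the form $f(T,(X-T)\bz)$. Here, $f$ is independent of $\bz$, has mean zero in $\theta$, and its Fourier coefficients $\hat f(T,\bp)$ form a continuous curve in $\ell^1$.

Each of these equations has a velocity $w\neq1$. The integral of the defect along the characteristics is therefore bounded in $\cW^0$ by
$$\sum_{\bp\neq0}\sup_{0\leq T\leq T_*}\Big|\int_0^T\hat f(T',\bp)\,e^{i(w-1)(\bp\cdot\bz)T'}dT'\Big|.$$
For each $\bp\neq0$, we have $|\bp\cdot\bz|\to\infty$ as $\lambda\to\infty$. By the Riemann--Lebesgue lemma and dominated convergence, the sum tends to zero, uniformly in $\bz$.

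Consequently, $Y^0$ solves the Duhamel form of \eqref{semi}, with the coefficients $W_Q$, up to an error $O(\delta_2)+o(1)$ in $C([0,T_*];\cW^0)$. Translations are isometries of $\cW^0$, the nonlinearity is a polynomial, and $Y^0$ and $W_Q$ are bounded independently of $\lambda$. Gronwall's inequality and a continuity argument complete the proof.
\end{proof}

\subsection{Proof of Proposition \ref{P:steer}}
Apply Lemma \ref{L:avg} with $\delta_1=\delta/(2\#\cJ)$. Truncating the Fourier series of $Z$ far enough, we obtain $Z'$ with $\|Z'\|\leq\|Z\|$ such that $W_Q^{Z'}$ satisfies \eqref{Wclose} with $\delta_2/2$, for every $\bz$. By \eqref{Psi}, we can write
$$\Psi^{Z'}=\re\sum_\ell\Gamma_\ell\,e^{i\nu_\ell T}e^{i\bp_\ell\cdot\theta}$$
as a finite sum with integer vectors $\bp_\ell$, where
\begin{equation}\label{cost}
\nu_\ell\geq0,\qquad\bp_\ell\cdot\bs>0,\qquad\sum_\ell\nu_\ell|\Gamma_\ell|\leq2\|Z\|.
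\end{equation}
Let $\lambda$ be large. Below, $o(1)$ refers to $\lambda\to\infty$, uniformly in $\ep$ and $N$.

\medskip
\emph{Step 1: The spectators and the wave numbers.}
If $\nu_\ell=0$, put $w_\ell=1$. If $\nu_\ell>0$, we use Lemma \ref{L:spec} to add a new carrier $s_\ell\in(0,2\pi)$ whose velocity $w_\ell=v(s_\ell)$ satisfies
$$|\lambda(\bp_\ell\cdot\bs)(1-w_\ell)-\nu_\ell|\leq1/\lambda.$$
Let $\cS=\{\pm s_\ell\}$ and $E_*=2\pi\lambda$. These do not depend on $\ep$ or $N$.

Let $\sigma_j$ be given by Proposition \ref{P:net} $(iv)$ for $j\in\cJ$, and put $\sigma_s=0$ for $s\in\cS$. If $N\ep^2\geq E_*$, we can choose $\zeta_j=-\zeta_{-j}$ within $1/\lambda$ of $\lambda\sigma_j$, and $\zeta_0$ within $1/\lambda$ of $\lambda\sigma_0$, such that
$$j+\ep^2\zeta_j\in\tfrac{2\pi}{N}\Z\quad(j\in\cJ\cup\cS),\qquad\ep^2\zeta_0\in\tfrac{2\pi}{N}\Z.$$
Put $\zeta_Q=\sum_{j\in Q}\zeta_j$, $\bz=(\zeta_0,(\zeta_Q)_{Q\in\cQ_+})$, and $z_\ell=\bp_\ell\cdot\bz$. Since the elements of $Q$ sum to $2\pi$, the numbers $\ep^2\zeta_Q$ and $\ep^2z_\ell$ lie in $\frac{2\pi}{N}\Z$. Moreover, $z_\ell>0$ and
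\begin{equation}\label{small}
\bz=\lambda\bs+o(1),\quad\sum_{j\in Q}v_j\zeta_j=\zeta_Q+o(1),\quad z_\ell(1-w_\ell)=\nu_\ell+o(1),\quad w_\ell=1+o(1).
\end{equation}

\medskip
\emph{Step 2: The potential generated by the long waves.}
Define
$$P_\ell(T,X)=\re\big\{-iz_\ell\Gamma_\ell\,e^{iz_\ell(X-w_\ell T)}\big\}.$$
If $\nu_\ell=0$, then $\alpha^{-1}P_\ell$ is a free solution to the equation for $n_+$. If $\nu_\ell>0$, we give the spectator the initial datum
$$A_{s_\ell}(0,X)=a_\ell\,e^{i\zeta_{s_\ell}X}\big(1+e^{i(z_\ell X+\theta_\ell)}\big),\qquad2c_{s_\ell}a_\ell^2\,e^{i\theta_\ell}=-iz_\ell\Gamma_\ell,$$
where $a_\ell\geq0$ and $\theta_\ell$ are real. A spectator belongs to no quartet, so by \eqref{intensity} its intensity is transported freely. Thus,
$$c_{s_\ell}|A_{s_\ell}(T,X)|^2=2c_{s_\ell}a_\ell^2+P_\ell(T,X).$$
Since $(1-w_\ell)c_{s_\ell}=-\alpha^2+o(1)$, it follows from \eqref{small}, \eqref{cost}, and \eqref{Zsmall} that
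\begin{equation}\label{specenergy}
\sum_{s\in\cS}\|A_s\|_\av^2=\sum_{\nu_\ell>0}\frac{2z_\ell|\Gamma_\ell|}{|c_{s_\ell}|}=\frac2{\alpha^2}\sum_\ell\nu_\ell|\Gamma_\ell|+o(1)\leq\delta^2
\end{equation}
for large $\lambda$. Altogether, the spectators and the free part $\alpha^{-1}\sum_{\nu_\ell=0}P_\ell$ of $n_+$ act on the carriers in $\cJ$ through the real potential $\sum_\ell P_\ell+P_*$, where $P_*$ is a constant.

\medskip
\emph{Step 3: Removing the potential.}
For $j\in\cJ$, put
$$\phi_j=\sum_\ell\frac{\om_j}{w_\ell-v_j}\re\big\{\Gamma_\ell\,e^{iz_\ell(X-w_\ell T)}\big\},\quad\textup{so that}\quad(\pa_T+v_j\pa_X)\phi_j=\om_j\sum_\ell P_\ell.$$
We substitute
$$A_j=B_j\exp\big(i\zeta_j(X-v_jT)-i\phi_j-i\om_jP_*T\big)$$
and subtract the free part from $n_+$. The system for the carriers in $\cJ$ then becomes exactly \eqref{semi}, with
$$W_Q=\exp\Big(i\sum_{j\in Q}\zeta_j(X-v_jT)-i\sum_{j\in Q}\phi_j\Big).$$
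By \eqref{small}, we have
\begin{equation}\label{phi}
\phi_j=\frac{\om_j}{1-v_j}\Psi^{Z'}\big(T,(X-T)\bz\big)+o(1)\quad\textup{in }C([0,T_*];\cW^0).
\end{equation}
Therefore, $W_Q=W_Q^{Z'}(T,(X-T)\bz)+o(1)$ in the same space, and \eqref{Wclose} holds for large $\lambda$.

Let $(B_j,n_\pm)$ be the solution given by Lemma \ref{L:avg}. Since $|\Psi^{Z'}|\leq2\varrho$, it follows from \eqref{rho} and \eqref{phi} that
$$\sum_{j\in\cJ}\sup_X\big|A_j-b_je^{i\zeta_j(X-v_jT)-i\om_jP_*T}\big|\leq\frac\delta2+2\varrho\Lambda_0+o(1)\leq\delta.$$
We fix $\lambda$ so large that this and all the preceding requirements hold.

\medskip
\emph{Step 4: Regularity and periodicity.}
With $\lambda$ fixed, the coefficients $W_Q$ are bounded in $C([0,T_*];\cW^4)$, uniformly in $\ep$ and $N$. The product estimate
$$\|f_1f_2\|_{\cW^4}\ls\|f_1\|_{\cW^4}\|f_2\|_{\cW^0}+\|f_1\|_{\cW^0}\|f_2\|_{\cW^4}$$
and Gronwall's inequality give the same for $(B_j,n_\pm)$. Each spectator envelope is now obtained by solving a linear transport equation with a known real potential, and its modulus is the one used in Step 2. We thus have a solution to \eqref{mod} that is uniformly bounded in $C([0,T_*];\cW^4)$. Its initial data have the required periodicity by Step 1.

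Finally, \eqref{mod} is invariant under adding constants $C_\pm$ to $m_\pm$ and multiplying every $A_j$ by $e^{-i\alpha\om_j(C_++C_-)T}$. Using this symmetry, we arrange that $m_\pm(0,\cdot)$ have mean zero. This changes only the phases $\psi_j$, and the proof is complete. \qed

\section{Linearized FPU flows}\label{sec:lin}

In this section and the next, we work under the hypotheses of Proposition \ref{P:conv}, and $0\leq t\leq T_*\ep^{-2}$. By \eqref{mod}, the time derivatives of the envelopes are bounded in $\cW^3$. Let $A_j^\flat$ be the part of $A_j$ with frequencies $|\zeta|\leq\ep^{-1}$, and put
$$a=\ep\sum_jA_j^\flat(\ep^2t,\ep^2y)\,\Xi_j.$$
The Fourier support of $a$ lies within distance $\ep$ of the carriers, and
\begin{equation}\label{a}
\|a\|_\cW\ls\ep,\qquad\|\cL a\|_\cW\ls\ep^3.
\end{equation}
By \eqref{norms}, we have $\|\cB(a,w)\|_\ep\ls\ep\|w\|_\ep$. A direct application of Gronwall's inequality would therefore reach only times of order $\ep^{-1}$. The next proposition reaches the time $T_*\ep^{-2}$.

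\begin{proposition}[Uniform bound for the linearized flow]\label{P:lin}
If $\ep$ is small and $\cL w=2\alpha\cB(a,w)+f$, then
$$\|w(t)\|_\ep\ls\|w(0)\|_\ep+\int_0^t\|f(t')\|_\ep\,dt'.$$
\end{proposition}

\begin{proof}
We denote by $\eta$ the frequency of $w$, by $\xi$ the output frequency, and by $\eta_1,\eta_2$ frequencies of $a$. The \emph{weighted symbol} of an operator is the absolute value of its symbol times $\vt(\eta)/\vt(\xi)$. For $\cB$, it is at most $\vt(\xi)\vt(\eta)$. If $\xi\equiv\eta_1+\eta$, then
\begin{equation}\label{onelow}
|\om(\xi)|+|\om(\eta)|\geq|\om(\eta_1)|\gs1.
\end{equation}

\emph{First normal form.}
Let $\Lambda\geq1$, and write $\cB=\cB_1+\cB_0$, where $\cB_1$ is the part on which $\min\{|\om(\xi)|,|\om(\eta)|\}\geq\Lambda\ep^2$. Then
\begin{equation}\label{B0}
\|\cB_0(a,w)\|_\ep\ls\Lambda^{1/2}\ep^2\|w\|_\ep.
\end{equation}
On the support of $\cB_1$, \eqref{threelow} gives $|\Phi|\gs\vt(\xi)^2\vt(\eta)^2$. By \eqref{onelow}, the weighted symbol of $\cB_1^\Phi$ is therefore bounded by a constant times
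\begin{equation}\label{B1sym}
\frac1{\vt(\xi)\vt(\eta)}\ls\Lambda^{-1/2}\ep^{-1}.
\end{equation}
We fix $\Lambda$ so large that $\|2\alpha\cB_1^\Phi(a,w)\|_\ep\leq\frac14\|w\|_\ep$. By \eqref{a}, we also have $\|\cB_1^\Phi(\cL a,w)\|_\ep\ls\ep^2\|w\|_\ep$.

\emph{Second normal form.}
The first step creates the trilinear term
$$\cC(a,a,w):=\cB_1^\Phi\big(a,\cB(a,w)\big).$$
Let $\eta'\equiv\eta_2+\eta$ be the intermediate frequency, which takes two values. By \eqref{B1sym}, the weighted symbol of $\cC$ is bounded by a constant times
\begin{equation}\label{Csym}
\max_{\eta'}\frac{\vt(\eta')\vt(\eta)}{\vt(\xi)\vt(\eta')}=\frac{\vt(\eta)}{\vt(\xi)}.
\end{equation}
Write $\eta_1=j+\ep^2\zeta_1$ and $\eta_2=l+\ep^2\zeta_2$ with $j,l\in\cJ$. Let $c>0$ be small, and write $\cC=\cC_1+\cC_0$, where $\cC_1$ is the part on which $l\neq-j$ and $|\om(\xi)|\leq c$.

On the support of $\cC_0$, either $\vt(\xi)\gs1$, or $l=-j$. In the latter case, $\xi\equiv\eta+\ep^2(\zeta_1+\zeta_2)$, so that \eqref{Csym} is at most $(1+|\zeta_1|+|\zeta_2|)^{1/2}$ by \eqref{weight}. As the envelopes are bounded in $\cW^1$, we obtain
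\begin{equation}\label{C0}
\|\cC_0(a,a,w)\|_\ep\ls\ep^2\|w\|_\ep.
\end{equation}
On the support of $\cC_1$, the frequency $\eta$ is within $O(c+\ep)$ of $-(j+l)$ modulo $2\pi$. Hence,
$$\Phi=-\big(\om_j+\om_l\pm\om(j+l)\big)+O(c+\ep).$$
By (N1) and \eqref{threelow}, we have $|\Phi|\gs1$ if $c$ and $\ep$ are small. Thus, the weighted symbol of $\cC_1^\Phi$ is $O(\ep^{-1})$, and
\begin{equation}\label{C1}
\begin{aligned}
\|\cC_1^\Phi(a,a,w)\|_\ep&\ls\ep\|w\|_\ep,\\
\|\cC_1^\Phi(\cL a,a,w)\|_\ep+\|\cC_1^\Phi(a,\cL a,w)\|_\ep&\ls\ep^3\|w\|_\ep.
\end{aligned}
\end{equation}

\emph{Conclusion.}
Put $z=w-2\alpha\cB_1^\Phi(a,w)+4\alpha^2\cC_1^\Phi(a,a,w)$. Then $\|z\|_\ep\sim\|w\|_\ep$, and \eqref{NF} gives
\begin{align*}
\cL z&=f+2\alpha\cB_0(a,w)-2\alpha\cB_1^\Phi(\cL a,w)-2\alpha\cB_1^\Phi(a,f)-4\alpha^2\cC_0(a,a,w)\\
&\quad+4\alpha^2\big\{\cC_1^\Phi(\cL a,a,w)+\cC_1^\Phi(a,\cL a,w)+\cC_1^\Phi(a,a,\cL w)\big\}.
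\end{align*}
Since $\|\cL w\|_\ep\ls\ep\|w\|_\ep+\|f\|_\ep$, the bounds \eqref{B0}--\eqref{C1} yield
$$\|\cL z\|_\ep\ls\ep^2\|z\|_\ep+\|f\|_\ep.$$
The group $e^{-tD}$ is isometric, so Gronwall's inequality completes the proof.
\end{proof}

\section{Convergence from FPU to the modulation system}\label{sec:conv}

\subsection{An approximate solution}
Let $U_1=\sum_jA_j\Xi_j$.

\begin{lemma}\label{L:WKB}
There is a real function $U=\ep U_1+\ep^2U_2+\ep^3U_3$ with $\|U_2\|_\cW+\|U_3\|_\cW\ls1$ such that
$$\big\|\cL U+D(\chi F(U))\big\|_\ep\ls\ep^4.$$
The functions $U_2$ and $U_3$ are polynomials in $A_j\Xi_j$, $m_\pm$, and $e^{2\pi iy}$ with constant coefficients.
\end{lemma}

\begin{proof}
Consider a term $S=f(T,X)e^{i(\xi y-\nu t)}$, with $f$ and $\pa_Tf$ bounded in $\cW^3$. Taylor's theorem for $\om$ gives
\begin{equation}\label{taylor}
DS=\big\{i\om(\xi)f+\ep^2v(\xi)\pa_Xf+O_{\cW^1}(\ep^4)\big\}e^{i(\xi y-\nu t)}.
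\end{equation}
We call $S$ resonant if $\nu=\om(\xi)$. If $S$ is not resonant, we define its corrector by
$$\mathcal NS=\frac{\om(\xi)}{\nu-\om(\xi)}S.$$
Then $\cL\mathcal NS+DS=O_{\cW^1}(\ep^2)e^{i(\xi y-\nu t)}$. By \eqref{norms} and \eqref{packet}, it follows that
\begin{equation}\label{corr}
\|\cL\mathcal NS+DS\|_\ep\ls\begin{cases}\ep^2&\textup{if }\om(\xi)\neq0,\\ \ep&\textup{in all cases}.\end{cases}
\end{equation}
We expand
$$\chi F(U)=\ep^2\alpha\chi U_1^2+\ep^3\chi\big(2\alpha U_1U_2+\beta U_1^3\big)+O_\cW(\ep^4).$$
By \eqref{norms}, the last term contributes $O(\ep^4)$ to the residual.

\emph{Second order.}
We have
$$\alpha\chi U_1^2=\alpha\rho\,(1+e^{2\pi iy})+\frac\alpha2(1+e^{2\pi iy})\sum_{l\neq-j}A_jA_l\Xi_j\Xi_l.$$
By (N1) and \eqref{threelow}, every term in the last sum is nonresonant and has $\om(\xi)\neq0$. Let $U_2$ be the sum of their correctors and of $m_++m_-e^{2\pi iy}$. By \eqref{corr}, the nonresonant terms contribute $O(\ep^4)$. Since $v(0)=1$ and $v(2\pi)=-1$, the second equation in \eqref{mod} and \eqref{taylor} show that the mean flow and the terms with $\rho$ leave a residual $O_\cW(\ep^6)$.

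At integer points, the two correctors of a pair $(j,l)$ add up to $\alpha K_{jl}A_jA_l\Xi_j\Xi_l$, by \eqref{K}. Thus,
$$\chi U_2=\chi\Big\{m_++m_-+\alpha\sum_{l\neq-j}K_{jl}A_jA_l\Xi_j\Xi_l\Big\}.$$

\emph{Third order.}
With the convention $K_{j,-j}=0$, the cubic source is
$$\frac{1+e^{2\pi iy}}2\Big\{2\alpha(m_++m_-)\sum_jA_j\Xi_j+\sum_{j_1,j_2,j_3}\big(\beta+2\alpha^2K_{j_1j_2}\big)\prod_{i=1}^3A_{j_i}\Xi_{j_i}\Big\}.$$
Let $U_3$ be the sum of the correctors of its nonresonant terms. By \eqref{corr}, these terms contribute $O(\ep^4)$. The resonant terms are multiples of $\Xi_j$ with $j\in\cJ$, and their coefficients are as follows.
\begin{itemize}
\item The mean flow gives $\alpha(m_++m_-)A_j$.
\item Without the factor $e^{2\pi iy}$, \eqref{four} shows that a triple is resonant only if it is a permutation of some $(j,l,-l)$. For each $l>0$ with $l\neq|j|$, the six permutations give
$$\big(3\beta+2\alpha^2(K_{jl}+K_{j,-l})\big)|A_l|^2A_j=g|A_l|^2A_j,$$
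by Lemma \ref{L:K}. The three permutations of $(j,j,-j)$ give
$$\big(\tfrac32\beta+\alpha^2K_{jj}\big)|A_j|^2A_j=(g+d_j)|A_j|^2A_j.$$
\item With the factor $e^{2\pi iy}$, a triple is resonant exactly when $\Omega=0$. By (N2), it then consists of the negatives of the elements of $Q\setminus\{j\}$, for some $Q\ni j$, and $e^{2\pi iy}\Xi_{j_1}\Xi_{j_2}\Xi_{j_3}=\Xi_j$. By Lemma \ref{L:K}, its six permutations give
$$\big(3\beta+2\alpha^2(K_{j_1j_2}+K_{j_1j_3}+K_{j_2j_3})\big)\overline{A_{Q\setminus j}}=g\,\overline{A_{Q\setminus j}}.$$
\end{itemize}
The sum of these coefficients is the expression in braces in \eqref{mod}. By \eqref{taylor}, the resonant terms therefore cancel $\ep\cL U_1$ up to $O_\cW(\ep^5)$, which is $O(\ep^4)$ in the weighted norm. The construction commutes with complex conjugation, so $U$ is real.
\end{proof}

\subsection{Proof of Proposition \ref{P:conv}}
Let $u(0)$ be $U(0)$ with its Fourier components at $\xi=0$ and $\xi=2\pi$ removed. These components are $O(\ep^3)$. Indeed, by (N1) and the assumption on the means of $m_\pm$, the functions $U_1$ and $U_2$ contribute to them only through envelope frequencies $|\zeta|\gs\ep^{-2}$. If the periodicity hypothesis holds, then $u(0)$ is $N$-periodic by the last statement of Lemma \ref{L:WKB}.

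Since $F$ is analytic near $0$, \eqref{scalar} is an ordinary differential equation in a small ball of $\cW$. Its flow preserves reality, periodicity, and the coefficients at $0$ and $2\pi$. Put $w=u-U$, so that $\|w(0)\|_\ep\ls\ep^2$. We work on the maximal subinterval of $[0,T_*\ep^{-2}]$, starting at $0$, on which
\begin{equation}\label{boot}
\|w(t)\|_\ep\leq\ep^{15/8}.
\end{equation}
Since $\|U-a\|_\cW\ls\ep^2$, we have
$$F(U+w)-F(U)=2\alpha aw+\alpha w^2+O_\cW\big(\ep^2\|w\|_\cW\big).$$
By Lemma \ref{L:WKB} and \eqref{norms}, it follows that
\begin{equation}\label{weq}
\cL w=2\alpha\cB(a,w)+\alpha\cB(w,w)+f_0,\qquad\|f_0\|_\ep\ls\ep^2\|w\|_\ep+\ep^4.
\end{equation}
In particular, $\|\cL w\|_\ep\ls\ep\|w\|_\ep+\ep^4$.

The term $\cB(w,w)$ requires one more normal form. With both inputs measured in $\|\cdot\|_\ep$, the weighted symbol of $\cB$ is at most $\vt(\xi)\vt(\eta_1)\vt(\eta_2)$. Write $\cB=\cB_2+\cB_3$, where $\cB_2$ is the part on which $|\om(\xi)|$, $|\om(\eta_1)|$, and $|\om(\eta_2)|$ are all at least $\ep^{1/4}$. By \eqref{threelow},
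$$\|\cB_3(f_1,f_2)\|_\ep\ls\ep^{1/8}\|f_1\|_\ep\|f_2\|_\ep,\qquad\|\cB_2^\Phi(f_1,f_2)\|_\ep\ls\ep^{-3/8}\|f_1\|_\ep\|f_2\|_\ep.$$
Put $\tilde w=w-\alpha\cB_2^\Phi(w,w)$. Then $\|\tilde w\|_\ep\sim\|w\|_\ep$ by \eqref{boot}. By \eqref{NF} and \eqref{weq}, we have $\cL\tilde w=2\alpha\cB(a,\tilde w)+f$, where
$$f=f_0+\alpha\cB_3(w,w)+2\alpha^2\cB\big(a,\cB_2^\Phi(w,w)\big)-2\alpha\cB_2^\Phi(\cL w,w).$$
The preceding bounds and \eqref{boot} give
$$\|f\|_\ep\ls\ep^2\|w\|_\ep+\ep^4+\ep^{1/8}\|w\|_\ep^2\ls\ep^2\|w\|_\ep+\ep^4.$$
By Proposition \ref{P:lin} and Gronwall's inequality, we conclude that $\|w(t)\|_\ep\ls\ep^2$. For small $\ep$, this improves \eqref{boot}. Hence, the solution exists and obeys this bound up to the time $T_*\ep^{-2}$. Since $\|U-\ep U_1\|_\cW\ls\ep^2$, the proposition follows. \qed

\section{Proof of the main results}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{main}]
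We apply Propositions \ref{P:net} and \ref{P:steer} with $\delta/4$ in place of $\delta$, and then Proposition \ref{P:conv} to the network $(\cJ\cup\cS,\cQ)$. This gives $T_*$, $E_*$, $\ep_*$ and, under \eqref{regime}, an $N$-periodic solution with $\sum_xr_x=\sum_xp_x=0$ and $\|u\|_\cW\ls\ep$. It has the form
$$\frac u\ep=\sum_{j\in\cJ,\ j>0}\sqrt{2\cE_j(\ep^2t/T_*)}\,\cos\big((j+\ep^2\zeta_j)y-\om_jt+\psi_j(\ep^2t)\big)+\sum_{s\in\cS}A_s\Xi_s+\mathcal R,$$
where $\sup_y|\mathcal R|\leq\delta/4+C\ep$. Put $k_i^N=k_i'+\ep^2\zeta_{k_i'}$.

For small $\ep$, the cosines are distinct normal modes. Since $(\sqrt x-\sqrt y)^2\leq|x-y|$, Proposition \ref{P:net} $(ii)$ shows that the first sum is within $\delta/4$, in $\|\cdot\|_\av$, of the sum in \eqref{mainest}. After truncation of their envelopes at $|\zeta|\leq\ep^{-1}$, the spectators have disjoint Fourier supports. Hence, the second sum has norm at most $\delta/4+O(\ep^4)$. Decreasing $\ep_*$ if necessary, we obtain \eqref{mainest}.
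\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $n$ be large. Take $k_1=k_0$, and let $k_2,\dots,k_n\in(0,2\pi)$ be a grid of spacing $2\pi/(n-1)$ that avoids $k_0$. Put $e_1(\tau)=1-\tau$ and $e_i(\tau)=\tau/(n-1)$ for $i\geq2$. We apply Theorem \ref{main} with a tolerance $\delta'\ll1/n$. Then $(i)$ is immediate. Moreover, the error in $(ii)$ is $O(1/n+\delta')$ for small $\ep$.

For $(iii)$, since $f$ is Lipschitz, we may replace $u(t_*)/\ep$ by the sum in \eqref{mainest} at a cost $O(\delta')$. By rational independence, for each fixed nonzero integer vector $\bp$, we have $\sum_ip_ik_i^N\notin2\pi\Z$ once $\ep$ is small. The mean of $\exp(ix\sum_ip_ik_i^N)$ over $x\in\Z/N\Z$ is then zero. By Weyl's criterion, as $\ep\to0$, the average in $(iii)$ is therefore approximated, uniformly in $N$ and in the phases, by the corresponding expectation for the random field
$$y\mapsto\sqrt{\frac2{n-1}}\sum_{i=2}^n\cos(k_i'y+\theta_i),$$
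where the $\theta_i$ are independent and uniformly distributed. As $n\to\infty$, the central limit theorem shows that this field converges in law to a centered Gaussian field with covariance
$$\frac1{2\pi}\int_0^{2\pi}\cos\big(k(y-y')\big)\,dk.$$
For $y,y'\in\frac12\Z$, this is $1$ if $y=y'$ and $0$ otherwise. Choosing first $n$, then $\delta'$, and finally $\ep_*$, we obtain $(iii)$.
\end{proof}

\appendix

\section{Optimality of the time scale}\label{app}

\begin{proof}[Proof of Proposition \ref{opt}]
We use the analogue of the third Toda integral, whose slow variation along FPU flows is also the basis of \cite{GMMP}:
$$\mathcal I=-\frac1{2N}\sum_x\Big\{(p_x+p_{x+1})V'(r_x)+\frac{2\alpha}3p_x^3\Big\}.$$
Its quadratic part is
$$\frac1{2N}\sum_{y\in\frac12\Z/N\Z}u(y)u(y+\tfrac12)=\sum_kv(k)E_k,$$
so that $\mathcal I=\sum_kv(k)E_k+O(\ep^3)$. By \eqref{FPU} and summation by parts,
$$\frac{d\mathcal I}{dt}=-\frac1{2N}\sum_x\big(V''(r_x)-2\alpha V'(r_x)-1\big)\big(p_{x+1}^2-p_x^2\big).$$
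Since $V''(r)-2\alpha V'(r)-1=gr^2+O(r^3)$, the right-hand side is $O(|g|\ep^4+\ep^5)$. Integration in time completes the proof.
\end{proof}

\end{document}
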